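\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bdy}{\partial}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\kh}{\mathrm{kh}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\tHFa}{\underline{\HFa}}
\newcommand{\CFAa}{\widehat{\mathit{CFA}}}
\newcommand{\DT}{\boxtimes}
\newcommand{\Disks}{\mathcal{D}}
\newcommand{\pts}{\mathbf{p}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cone}{Cone}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

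\begin{document}
\title{Khovanov homology and compressing disks in tangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Khovanov's invariant of a tangle, with any number of endpoints, determines which curves on the boundary sphere bound disks in the complement of the tangle. In fact, the total ranks of the Khovanov homologies of the closures of the tangle, over $\mathbb{F}_2$, already do so. It follows that these ranks distinguish each trivial tangle from every other tangle, that Conway mutation is the only regluing along a sphere which always preserves them, and that a tangle in $S^2\times[0,1]$ whose Khovanov bimodule is invertible is a braid. The proof doubles the tangle and converts Alishahi-Lipshitz's non-vanishing theorem for twisted Heegaard Floer homology into a statement about growth of ranks.
\end{abstract}

\maketitle
\tableofcontents

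\section{Introduction}\label{sec:intro}

Khovanov homology was introduced as a categorification of the Jones polynomial~\cite{Kh00}, and its definition gives little hint of what it knows about the topology of a link. Through its relations with Floer homology, it is now known to detect the unknot~\cite{KM11}, unlinks~\cite{HN13,BS15}, and split links~\cite{LS22}. The theory extends to tangles: Khovanov assigns to a tangle $T$ with $2n$ endpoints a complex $C(T)$ of projective modules over an algebra $H^n$, the \emph{arc algebra}~\cite{Kh02}. Much less is known about what $C(T)$ detects. For $n=2$ there is a description by immersed curves, due to Kotelskiy-Watson-Zibrowius~\cite{KWZ19}, and these curves detect split tangles~\cite{KLMWZ24}; the methods are particular to four endpoints. The goal of this paper is to settle, for every $n$, whether Khovanov's invariant detects compressing disks, trivial tangles, and braids.

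\begin{convention}
Fix $n\geq2$ and a set $\pts$ of $2n$ points on the boundary of the $3$-ball $B$, and let $S=\bdy B\setminus\pts$. A \emph{tangle} is a properly embedded compact $1$-manifold $T\subset B$ with $\bdy T=\pts$, up to isotopy rel boundary. Closed components are allowed. All Khovanov and Floer groups have coefficients in $\FF=\mathbb{F}_2$ or in modules over $\FF$, and we ignore all gradings.
\end{convention}

A simple closed curve in $S$ is \emph{essential} if there are at least two points of $\pts$ on each side of it. The \emph{disk set} $\Disks(T)$ is the set of isotopy classes of essential curves which bound disks in $B\setminus T$.

Given tangles $U$ and $T$, gluing the mirror image $\overline U$ to $T$ gives a link in $S^3$. Set
\begin{equation}\label{eq:pairing}
\langle U,T\rangle=\dim\Kh(\overline U\cup T)=\dim H_*\Mor_{H^n}\bigl(C(U),C(T)\bigr).
\end{equation}
Call $T$ and $T'$ \emph{numerically equivalent}, written $T\sim T'$, if $\langle U,T\rangle=\langle U,T'\rangle$ for all $U$. This holds, in particular, if $C(T)$ and $C(T')$ are homotopy equivalent over $\ZZ$ or $\FF$, with or without their gradings. Our main result is:

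\begin{theorem}\label{thm:main}
If $T\sim T'$ then $\Disks(T)=\Disks(T')$. In particular, $C(T)$ determines the disk set of $T$, and so detects whether $S$ is incompressible in $B\setminus T$.
\end{theorem}

The disk set is read off from an explicit family of closures.

\begin{construction}\label{con:band}
Let $\delta\subset\bdy B$ be an embedded arc meeting $\pts$ exactly in its endpoints. Let $R_{\delta,j}\subset S^2\times[0,1]$ be the result of surgery on $\pts\times[0,1]$ along a band with core $\delta\times\{1/2\}$ and $j$ half twists. We write $R_{\delta,j}T$ for the result of attaching this to the outside of $(B,T)$. The mapping class group $\Mod(S)$ also acts on tangles, by attaching braids, and $\tau_\gamma$ denotes the Dehn twist along a curve $\gamma$.
\end{construction}

\begin{theorem}\label{thm:criterion}
An essential curve $\gamma$ lies in $\Disks(T)$ if and only if the sequence
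\[
\langle T,\;R_{\delta,j}\,\tau_\gamma^k\,T\rangle,\qquad j\in\ZZ,
\]
is bounded for both $k=0$ and $k=2$ and for every arc $\delta$ which crosses $\gamma$ exactly once.
\end{theorem}
(Corollary~\ref{cor:effective} gives a version which needs only finitely many computations.)

There are three applications. Recall that a tangle is \emph{trivial} if it consists of $n$ arcs which can be isotoped simultaneously into $\bdy B$.

\begin{theorem}\label{thm:trivial}
If $T_0$ is a trivial tangle and $T\sim T_0$ then $T$ is isotopic to $T_0$.
\end{theorem}

\begin{theorem}\label{thm:mutation}
Let $\phi\in\Mod(S)$. Then $\phi T\sim T$ for all tangles $T$ if and only if either $\phi$ is the identity, or $n=2$ and $\phi$ is one of the three Conway mutations.
\end{theorem}

So, for $n\geq3$, a braid which acts trivially on complexes of projective $H^n$-modules, even up to grading shifts, is trivial in $\Mod(S)$. Of course, braids which are trivial in $\Mod(S)$ do not change any tangle.

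\begin{theorem}\label{thm:braid}
Let $Q\subset S^2\times[0,1]$ be a properly embedded compact $1$-manifold with boundary $\pts\times\{0,1\}$. Then $\langle QU,QV\rangle=\langle U,V\rangle$ for all tangles $U$ and $V$ if and only if $Q$ is isotopic in $S^2\times[0,1]$ to a braid. In particular, if the $H^n$-bimodule associated to a diagram of $Q$ is invertible then $Q$ is a braid.
\end{theorem}

The strategy comes from Alishahi and Lipshitz~\cite{AL19}. Sharpening a theorem of Ni's~\cite{Ni13}, they showed that twisted Heegaard Floer homology vanishes exactly when the twisting class is non-zero on some embedded sphere. They then observed that a morphism complex computes the invariant of a double, and that doubling turns disks into spheres. Two more steps are needed here. First, the ranks~\eqref{eq:pairing} involve no twisted coefficients, so we recover the twisted rank as a rate of growth. Second, the double sees that there is a disk but not which curve bounds it, so we compare the double with a twisted double, using a theorem of Gordon-Luecke's on reducible Dehn fillings.

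\begin{remark}
The first step produces a statement about links, Proposition~\ref{prop:growth}, which should be regarded as a numerical form of Lipshitz-Sarkar's split link detection theorem~\cite{LS22}; their proof also rests on~\cite{AL19}. Twisted bands between the two sides of a split link were studied by Wang~\cite{Wa22}.

Theorems~\ref{thm:trivial}, \ref{thm:mutation}, and~\ref{thm:braid} have relatives in other settings. Bordered Floer homology detects handlebodies, up to L-space summands~\cite{AL24}. Clarkson proved an analogue of Theorem~\ref{thm:mutation} for Heegaard Floer homology~\cite{Cl17}, and Khovanov-Seidel proved faithfulness of a different categorical braid action~\cite{KS02}. Sutured Khovanov homology, an invariant of tangles in $D^2\times[0,1]$, detects the trivial braid~\cite{BG15} and distinguishes braids from other tangles~\cite{GN14}. That invariant uses the side of the cylinder, which is not available in $S^2\times[0,1]$.
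\end{remark}

\begin{remark}
Bordered-sutured Floer homology detects whether a single given arc of a tangle is boundary parallel~\cite{AL19}. Numerical equivalence does not. Reduced Khovanov homology over $\FF$ is multiplicative under connected sums of links, whichever components are used. So, moving a local knot from one arc of $T$ to another does not change the numerical equivalence class.
\end{remark}

The plan of the paper is as follows. Section~\ref{sec:background} states the results we quote. Section~\ref{sec:growth} turns non-vanishing of twisted Floer homology into growth of Khovanov homology. Section~\ref{sec:disks} proves Theorems~\ref{thm:main} and~\ref{thm:criterion}, Section~\ref{sec:trivial} proves Theorems~\ref{thm:trivial} and~\ref{thm:mutation}, and Section~\ref{sec:braid} proves Theorem~\ref{thm:braid}. Section~\ref{sec:effective} gives the finite criterion.

\section{Background}\label{sec:background}

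\subsection{Khovanov homology}
Write $\kh(L)=\dim\Kh(L)$. This number does not depend on the orientation of $L$, is unchanged by mirroring, and is multiplicative under split unions. It is at least $2^{|L|}$, where $|L|$ is the number of components~\cite{Lee05}, and is twice the dimension of reduced Khovanov homology~\cite{Sh14}. By Kronheimer-Mrowka's theorem~\cite{KM11}, then, $\kh(L)=2$ if and only if $L$ is the unknot. Ozsv\'ath-Szab\'o's spectral sequence~\cite{OS05} gives
\begin{equation}\label{eq:OS}
\kh(L)\geq2\dim\HFa(\Sigma(L)),
\end{equation}
where $\Sigma(L)$ is the branched double cover.

The second equality in~\eqref{eq:pairing} follows from Khovanov's gluing theorem~\cite{Kh02}, since the complex of $\overline U$ is dual to $C(U)$. Gluing also shows that attaching a tangle $Q\subset S^2\times[0,1]$ acts on $C(T)$ by tensoring with a complex of bimodules. The following observation lets us use tests which involve $T$ twice.

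\begin{lemma}\label{lem:self-pair}
If $T\sim T'$ then $\langle T,QT\rangle=\langle T',QT'\rangle$ for every $Q\subset S^2\times[0,1]$.
\end{lemma}
\begin{proof}
The pairing is symmetric, because $\overline U\cup T$ and $\overline T\cup U$ are mirror images. Also, $\langle U,QT\rangle=\langle\overline QU,T\rangle$, where $\overline Q$ is the image of $Q$ under reflection of $[0,1]$. So,
\[
\langle T,QT\rangle=\langle\overline QT,T\rangle=\langle\overline QT,T'\rangle=\langle QT',T\rangle=\langle QT',T'\rangle=\langle T',QT'\rangle.\qedhere
\]
\end{proof}

\subsection{Twisted coefficients}
Let $Y$ be a closed, oriented $3$-manifold and $\Lambda$ the universal Novikov field over $\FF$. A closed $2$-form $\omega$ on $Y$ makes $\Lambda$ into an $\FF[H_2(Y)]$-module $\Lambda_\omega$.

\begin{theorem}\cite[Theorem 1.1]{AL19}\label{thm:AL}
The group $\tHFa(Y;\Lambda_\omega)$ vanishes if and only if there is an embedded $2$-sphere in $Y$ over which $\omega$ has non-zero integral.
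\end{theorem}

Given an oriented knot $\kappa\subset Y$, let $A\in H_2(Y)$ act on $\FF[t,t^{-1}]$ by $t^{A\cdot\kappa}$, and set
\[
r(Y,\kappa)=\dim_{\FF(t)}\tHFa(Y;\FF(t)).
\]
If $\omega$ is Poincar\'e dual to $\kappa$ then $\Lambda_\omega$ is a field extension of $\FF(t)$. Hence:

\begin{corollary}\label{cor:nonzero}
If $Y$ contains no non-separating $2$-sphere then $r(Y,\kappa)\geq1$ for every $\kappa$.
\end{corollary}

\subsection{Bordered solid tori}
The torus algebra has idempotents $\iota_0,\iota_1$ and is generated by $\rho_1=\iota_0\rho_1\iota_1$, $\rho_2=\iota_1\rho_2\iota_0$, and $\rho_3=\iota_0\rho_3\iota_1$, with relations $\rho_2\rho_1=\rho_3\rho_2=0$. Write $\rho_{12}=\rho_1\rho_2$ and $\rho_{23}=\rho_2\rho_3$. The type $D$ structures of the $0$-framed and $(-q)$-framed solid tori ($q\geq1$), and the totally twisted type $D$ structure of the $\infty$-framed solid torus, are
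\begin{align*}
N_0&:\quad \delta^1z=\rho_{12}\otimes z,\\
N_{-q}&:\quad \delta^1x=\rho_1\otimes y_1+\rho_3\otimes y_q,\qquad \delta^1y_1=0,\qquad \delta^1y_{i+1}=\rho_{23}\otimes y_i\quad(1\leq i<q),\\
\underline N_\infty&:\quad \delta^1u=\rho_{23}\otimes tu
\end{align*}
\cite[Chapter 11]{LOT18}. Here $\underline N_\infty$ is free of rank one over $\FF[t,t^{-1}]$.

Let $M$ be a bordered $3$-manifold with torus boundary, and fix a finitely generated, bounded model for $\CFAa(M)$. By the pairing theorem, $\CFAa(M)\DT N_0$ and $\CFAa(M)\DT N_{-q}$ compute $\HFa$ of the corresponding Dehn fillings. By the twisted pairing theorem~\cite[Theorem 9.44]{LOT18}, $\CFAa(M)\DT\underline N_\infty$ computes $\tHFa(Y;\FF[t,t^{-1}])$, where $Y$ is the $\infty$-filling and $\kappa$ is its core.

\subsection{Three-manifold topology}
Let $M$ be a compact, orientable, irreducible $3$-manifold with a torus boundary component $\bdy_0M$. Write $M(\alpha)$ for the filling along a slope $\alpha$ on $\bdy_0M$, and $\Delta$ for the distance between slopes.

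\begin{theorem}[Gordon-Luecke~\cite{GL96}]\label{thm:GL}
If $M(\alpha)$ and $M(\beta)$ are reducible then $\Delta(\alpha,\beta)\leq1$.
\end{theorem}

\begin{theorem}[Wu~\cite{Wu92}]\label{thm:Wu}
Let $F\subset\bdy M\setminus\bdy_0M$ be a surface which is incompressible in $M$ but compressible in $M(\alpha)$ and $M(\beta)$, where $\Delta(\alpha,\beta)\geq2$. Then there is an incompressible annulus in $M$ with one boundary component on $F$ and the other on $\bdy_0M$.
\end{theorem}

We also use two existence and non-existence statements. First, if $L$ is a non-split link then $\Sigma(L)$ contains no non-separating sphere. Indeed, $L$ is a connected sum of non-split prime links, whose branched double covers are irreducible by the equivariant sphere theorem (see~\cite[Section 5]{HN10}). Second, for each $m\geq2$ there is a tangle with $2m$ endpoints whose exterior is irreducible and whose disk set is empty~\cite{My93}.

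Finally, a curve in $S$ surrounding a single point of $\pts$ never bounds a disk in $B\setminus T$, because it has non-zero mod $2$ linking number with $T$. So, $S$ is incompressible in $B\setminus T$ if and only if $\Disks(T)=\emptyset$.

\section{Growth results}\label{sec:growth}
The next lemma is in the spirit of the surgery triangles with $\FF[\ZZ/q]$-coefficients of Ozsv\'ath-Szab\'o~\cite{OS04} and Hedden-Mark~\cite{HM18}. We give a direct proof in the generality we need.

\begin{lemma}\label{lem:growth}
Let $M$ be a compact, connected, oriented $3$-manifold with torus boundary, let $\mu,\lambda$ be a basis for $H_1(\bdy M)$, and let $\kappa$ be the core of $M(\mu)$. For all $j,j'\in\ZZ$,
\[
\dim\HFa(M(\lambda+j\mu))+\dim\HFa(M(\lambda+j'\mu))\geq|j-j'|\;r(M(\mu),\kappa).
\]
\end{lemma}
\begin{proof}
Let $q=|j-j'|$, which we may assume is positive. Parametrize $\bdy M$ so that $M(\mu)$ is the $\infty$-filling and the other two manifolds are the $0$- and $(-q)$-fillings, in some order.

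Define $f\colon N_{-q}\to N_0$ by
\[
f(x)=1\otimes z,\qquad f(y_1)=\rho_2\otimes z,\qquad f(y_i)=0\quad(i>1).
\]
This is a homomorphism: on $x$ the two terms $\rho_{12}\otimes z$ cancel, and every other term contains $\rho_2\rho_1$ or $\rho_3\rho_2$. In $\Cone(f)$ we have
\[
\delta^1x=1\otimes z+\rho_1\otimes y_1+\rho_3\otimes y_q,\qquad\delta^1y_1=\rho_2\otimes z.
\]
The elements $x$ and $\delta^1x$ generate a contractible substructure. In the quotient, $z$ becomes $\rho_1\otimes y_1+\rho_3\otimes y_q$. So, the quotient has generators $y_1,\dots,y_q$, with
\[
\delta^1y_1=\rho_{23}\otimes y_q,\qquad\delta^1y_{i+1}=\rho_{23}\otimes y_i.
\]
That is, $\Cone(f)\simeq\underline N_\infty/(t^q-1)$. Setting $C=\CFAa(M)\DT\underline N_\infty$, it follows that the left side of the desired inequality is at least $\dim H_*\bigl(C/(t^q-1)\bigr)$.

Now, $C$ is free of some finite rank $a$ over the principal ideal domain $\FF[t,t^{-1}]$. If its differential has rank $b$ over $\FF(t)$ then $r(M(\mu),\kappa)=a-2b$. By Smith normal form, the differential on $C/(t^q-1)$ has rank at most $qb$ over $\FF$. Therefore $\dim H_*\bigl(C/(t^q-1)\bigr)\geq qa-2qb$, as desired.
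\end{proof}

\begin{proposition}\label{prop:growth}
Let $L\subset S^3$ be a non-split link and $\delta$ an embedded arc meeting $L$ exactly in its endpoints. Let $L_j$ be the result of surgery on $L$ along a band with core $\delta$ and $j$ half twists. Then
\[
\kh(L_j)+\kh(L_0)\geq2|j|.
\]
\end{proposition}
\begin{proof}
A ball neighborhood of $\delta$ meets $L$ in a trivial two-strand tangle. Let $M$ be the branched double cover of the complement of this ball. Replacing the tangle by the $j$-twisted band changes the solid torus which covers the ball, and for a suitable basis we have $\Sigma(L)=M(\mu)$ and $\Sigma(L_j)=M(\lambda+j\mu)$. Since $L$ is non-split, $\Sigma(L)$ has no non-separating sphere. So, the result follows from Corollary~\ref{cor:nonzero}, Lemma~\ref{lem:growth}, and Inequality~\eqref{eq:OS}.
\end{proof}

\section{Khovanov homology detects compressing disks}\label{sec:disks}
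Fix a tangle $T$ and an essential curve $\gamma$, and let
\[
D^k(T)=\overline T\cup\tau_\gamma^kT.
\]
We think of $(S^3,D^k(T))$ as two copies of $(B,T)$, glued by a homeomorphism which is the identity outside a thin annulus around $\gamma$. Equivalently, it is obtained from the double $(S^3,D^0(T))$ by $\pm1/k$ surgery on $\gamma$, with a sign which will not matter.

If $\gamma$ bounds a disk then every $D^k(T)$ is split by the double of that disk. The following is a converse.

\begin{lemma}\label{lem:nonsplit}
Suppose that $\gamma\notin\Disks(T)$. Then there are an integer $k\in\{0,2\}$, an arc $\delta$ as in Construction~\ref{con:band} which crosses $\gamma$ once, and a non-split sublink $L^*\subset D^k(T)$ containing $\bdy\delta$, so that the rest of $D^k(T)$ lies in a ball disjoint from $L^*\cup\delta$.
\end{lemma}
\begin{proof}
Call a ball in $B\setminus\gamma$ \emph{removable} if it is either bounded by a sphere in the interior of $B\setminus T$, or cut off from $B$ by a properly embedded disk disjoint from $T$. Choose a finite family $\mathcal B$ of disjoint removable balls which contains as many components of $T$ as possible. Let $T^*\subset B$ be the union of the remaining components, and let $S^*=\bdy B\setminus\bdy T^*$.

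The balls in $\mathcal B$ can be shrunk to small neighborhoods of points by an isotopy fixing $T^*\cup\gamma$. So, any sphere or properly embedded disk in $B\setminus T^*$ can be moved off them by such an isotopy. This has three consequences:
\begin{enumerate}
\item The curve $\gamma$ does not bound a disk in $B\setminus T^*$. In particular, there are endpoints of $T^*$ on both sides of $\gamma$.
\item The exterior of $T^*$ is irreducible.
\item The surface $S^*\setminus\gamma$ is incompressible in $B\setminus T^*$.
\end{enumerate}
For the first, such a disk could be made disjoint from $T$. For the other two, a reducing sphere or compressing disk would give a removable ball which contains a component of $T^*$ and whose frontier is disjoint from the members of $\mathcal B$. Adding this ball to $\mathcal B$, and discarding the members inside it, would contradict maximality.

Let $Z$ be the exterior of the link $D^0(T^*)\cup\gamma$. The surface $S^*\setminus\gamma$ cuts $Z$ into two copies of the exterior of $T^*$. By the second and third statements, $Z$ is irreducible. The exteriors of $D^0(T^*)$ and $D^2(T^*)$ are Dehn fillings of $Z$ along the torus around $\gamma$, with slopes at distance $2$. By Theorem~\ref{thm:GL}, at least one of them is irreducible. Choose $k\in\{0,2\}$ so that $L^*=D^k(T^*)$ is non-split.

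By the first statement, there is an arc $\delta\subset\bdy B$ joining two endpoints of $T^*$ which crosses $\gamma$ once, misses the balls in $\mathcal B$, and has interior disjoint from $\pts$. The gluing map is the identity where these balls meet $\bdy B$. So, their copies in the two halves of $S^3$ fit together to form disjoint balls. These miss $L^*\cup\delta$ and contain $D^k(T)\setminus L^*$. Join them by thin tubes to obtain a single ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The number $\langle T,R_{\delta,j}\tau_\gamma^kT\rangle$ is $\kh(L_j)$, where $L_j$ is obtained from $D^k(T)$ by surgery along the band with core $\delta$ and $j$ half twists.

Suppose that $\gamma$ bounds a disk in $B\setminus T$. The two copies of this disk form a sphere which is disjoint from $D^k(T)$ and meets $\delta$ once. Rotating one side of the sphere through $2\pi$, about the axis of the band, is an isotopy from $L_j$ to $L_{j\pm2}$. Thus, $\kh(L_j)$ takes at most two values.

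Suppose instead that $\gamma\notin\Disks(T)$, and choose $k$, $\delta$, and $L^*$ as in Lemma~\ref{lem:nonsplit}. Then $L_j$ is the split union of the band surgery $L_j^*$ on $L^*$ and a fixed, possibly empty, link. By Proposition~\ref{prop:growth},
\[
\kh(L_j)\geq\kh(L_j^*)\geq2|j|-\kh(L_0^*),
\]
which is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:self-pair}, the sequences in Theorem~\ref{thm:criterion} are the same for $T$ and $T'$.
\end{proof}

\section{Trivial tangles and mutations}\label{sec:trivial}

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
Isotope the arcs of $T_0$ to disjoint arcs in $\bdy B$, and let $D_1,\dots,D_n\subset\bdy B$ be disjoint disk neighborhoods of these arcs. Each $\bdy D_i$ lies in $\Disks(T_0)$, and so in $\Disks(T)$ by Theorem~\ref{thm:main}. By an innermost circle argument, the curves $\bdy D_i$ bound disjoint disks in $B\setminus T$. These cut $B$ into balls $B_1,\dots,B_n$, with $D_i\subset\bdy B_i$, and a central ball.

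The central ball meets $T$ in a link $J_0$, possibly empty. Closing up $T\cap B_i$ by an arc in $D_i$ gives a link $J_i$. Choose $U$ so that $\overline U\cup T_0$ is the unknot. Then $\overline U\cup T$ is the split union of $J_0$ and a connected sum of $J_1,\dots,J_n$. Since $\kh(\overline U\cup T)=\langle U,T_0\rangle=2$, this link is the unknot. So, $J_0$ is empty and each $J_i$ is the unknot. Thus $T\cap B_i$ is a single arc, isotopic in $B_i$ to the arc in $D_i$ joining its endpoints.
\end{proof}

Call a curve in $S$ \emph{small} if it bounds a disk in $\bdy B$ containing exactly two points of $\pts$.

\begin{lemma}\label{lem:one-disk}
For each small curve $\gamma$ there is a tangle $T_\gamma$ with irreducible exterior and $\Disks(T_\gamma)=\{\gamma\}$.
\end{lemma}
\begin{proof}
Cut $B$ along a disk $D$ bounded by $\gamma$. Put an unknotted arc on a side with two points of $\pts$. On the other side put a tangle with irreducible exterior and empty disk set, or another unknotted arc if $n=2$. On both sides, the punctured boundary sphere is incompressible. The exterior of the resulting tangle is a boundary sum of irreducible manifolds, so is irreducible.

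Let $D'$ be a compressing disk for $S$. Arrange that $\bdy D'$ and $\gamma$ are in minimal position and that $D\cap D'$ contains no circles. If $D\cap D'\neq\emptyset$ then an outermost arc cuts off a subdisk of $D'$ lying on one side of $D$. Its boundary is trivial in the punctured sphere of that side, so $\bdy D'$ and $\gamma$ form a bigon, a contradiction. Hence $D'$ lies on one side. Then $\bdy D'$ is trivial in the punctured sphere of that side but essential in $S$, so it is parallel to $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mutation}]
Khovanov homology over $\FF$ is invariant under Conway mutation of links~\cite{Bl10}, which gives one direction.

Conversely, suppose that $\phi T\sim T$ for all $T$. Applying Theorem~\ref{thm:main} to $T_\gamma$ shows that $\phi(\gamma)=\gamma$ for every small curve $\gamma$. If $n=2$ then every essential curve is small, and the only mapping classes fixing all of them are the identity and the three Conway mutations. If $n\geq3$ then a small curve determines the twice-punctured disk it bounds, and hence the arc in that disk joining the punctures. So, $\phi$ preserves the isotopy class of every arc joining two points of $\pts$. Take a chain of $2n-1$ such arcs passing through all of $\pts$. Then $\phi$ fixes each point of $\pts$ and, after an isotopy, fixes the chain. The complement of the chain is a disk, so $\phi$ is isotopic to the identity.
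\end{proof}

\section{Invertible tangles}\label{sec:braid}
In this section we prove Theorem~\ref{thm:braid}. If $Q$ is a braid then $\overline QQ$ is the trivial braid, so $Q$ preserves the pairing. If the bimodule of $Q$ is invertible then tensoring with it preserves morphism groups, so again $Q$ preserves the pairing, by Equation~\eqref{eq:pairing}. It remains to show that a tangle which preserves the pairing is a braid.

So, suppose that $Q$ preserves the pairing, and let $P=\overline QQ$. Then
\begin{equation}\label{eq:P}
PV\sim V\qquad\text{for every tangle }V.
\end{equation}
Let $E$ be the exterior of $P$ in $S^2\times[0,1]$, and let $S_0$ and $S_1$ be the inner and outer planar surfaces in $\bdy E$.

\begin{lemma}\label{lem:E}
The tangle $P$ has no closed components, $E$ is irreducible, and $S_0$ and $S_1$ are incompressible in $E$.
\end{lemma}
\begin{proof}
If $V$ is trivial then so is $PV$, by~\eqref{eq:P} and Theorem~\ref{thm:trivial}. So, $P$ has no closed components. Further, no sphere in $E$ separates $S_0$ from $S_1$, since $PV$ would then have closed components. Any other sphere in $E$ bounds a ball in $S^2\times[0,1]$, which misses $P$. Thus $E$ is irreducible.

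Next, take $V$ with $\Disks(V)=\emptyset$. By Theorem~\ref{thm:main}, $\Disks(PV)=\emptyset$, so $S_1$ is incompressible in $E$. Since $\overline P=P$, so is $S_0$.
\end{proof}

\begin{lemma}\label{lem:annulus}
Every small curve $\gamma\subset S_0$ is disjoint from an essential curve $\gamma'\subset S_0$ which cobounds an incompressible annulus in $E$ with a curve in $S_1$.
\end{lemma}
\begin{proof}
Choose a small curve $\eta$ which intersects $\gamma$ essentially, and let $V=T_\eta$ be as in Lemma~\ref{lem:one-disk}. Then $S_0\setminus\gamma$ is incompressible in the exterior of $V$, and it is incompressible in $E$ by Lemma~\ref{lem:E}. Let $M$ be the exterior of $PV\cup\gamma$, and $\bdy_0M$ the torus around $\gamma$. Cutting $M$ along $S_0\setminus\gamma$ gives $E$ and the exterior of $V$. So, $M$ is irreducible and $S_1$ is incompressible in $M$.

The exteriors of $PV$ and $P\tau_\gamma^2V$ are fillings of $M$ along slopes at distance $2$. By~\eqref{eq:P} and Theorem~\ref{thm:main}, their disk sets are $\{\eta\}$ and $\{\tau_\gamma^2(\eta)\}$, so $S_1$ compresses in both. Theorem~\ref{thm:Wu} gives an incompressible annulus $A\subset M$ from $S_1$ to $\bdy_0M$.

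Curves in $S_1$ have linking number zero with $\gamma$. Hence $A\cap\bdy_0M$ is a zero-framed longitude of $\gamma$, and we may take it to be disjoint from $S_0$. By incompressibility and irreducibility, we may also assume that $A$ meets $S_0\setminus\gamma$ only in circles which are essential in $A$. The subannulus of $A$ adjacent to $S_1$ then lies in $E$, and joins $S_1$ to a non-contractible curve $\gamma'\subset S_0$ disjoint from $\gamma$. (If $A$ misses $S_0$, take $\gamma'$ parallel to $\gamma$.)

Finally, $\gamma'$ is homologous to $\pm\gamma$ in the complement of $PV$. The mod $2$ linking number with $PV$ is $0$ for a small curve and $1$ for a curve surrounding a single puncture. So, $\gamma'$ is essential.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:braid}]
By Lemma~\ref{lem:E}, the pair $(E,S_0\cup S_1)$ has a characteristic submanifold $X$~\cite{JS79,Jo79}. Its components are $I$-bundles and Seifert fibered spaces, the latter meeting $S_0\cup S_1$ only in annuli and tori. The surface $\Phi=X\cap S_0$ is incompressible in $S_0$, and every essential annulus can be homotoped into $X$. In particular, each curve $\gamma'$ from Lemma~\ref{lem:annulus} is isotopic into $\Phi$.

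We claim that some component of $\Phi$ is isotopic to $S_0$. If not then, since $\Phi$ contains an essential curve, $\bdy\Phi$ has an essential component $\zeta$. Choose a small curve $\gamma$ so that $\gamma$ and $\zeta$ fill $S_0$, for instance by applying a high power of a pseudo-Anosov map to any small curve. Lemma~\ref{lem:annulus} gives an essential curve which is disjoint, up to isotopy, from both $\gamma$ and $\zeta$. This is a contradiction.

The component of $X$ containing this copy of $S_0$ is an $I$-bundle. It also meets $S_1$, by Lemma~\ref{lem:annulus}, so it is a product $S_0\times[0,1]$. Its other end is an incompressible subsurface of $S_1$ homeomorphic to $S_1$, and hence is isotopic to $S_1$. The complement of this product in $S^2\times[0,1]$ consists of $2n$ balls, each meeting $P$ in a single arc from the inner sphere to the outer one. These arcs are unknotted in their balls, since $PV$ is trivial when $V$ is. Thus, $P$ is a braid.

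Lastly, consider the sphere between $\overline Q$ and $Q$. It separates the two ends of $S^2\times[0,1]$ and meets $P$ in $2n$ points, so it meets each strand once. It is incompressible in $E\cong S_0\times[0,1]$: of the two spheres produced by a compression, one would still separate the ends, and so would carry all $2n$ punctures. By Waldhausen's classification of incompressible surfaces in a product~\cite{Wal68}, it is isotopic to a level surface. Therefore $Q$ is a braid.
\end{proof}

\section{A computationally effective version}\label{sec:effective}
Theorem~\ref{thm:criterion} involves infinitely many arcs $\delta$. If one keeps the module structure as well as the ranks, only the endpoints of $\delta$ matter.

Each $p\in\pts$ determines a central element $x_p\in H^n$ with $x_p^2=0$, given by multiplication on the circle through $p$. On $\Mor_{H^n}(C(U),C(T))$, it acts as the usual basepoint operator of $\overline U\cup T$ at $p$. In particular, the image of $x_p$ is the reduced Khovanov complex based at $p$. Lipshitz and Sarkar proved that, for points $p,q$ on a link $L$, reduced Khovanov homology based at $p$ is free over $\FF[x_q]/(x_q^2)$ if and only if some sphere in $S^3\setminus L$ separates $p$ from $q$~\cite{LS22}.

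\begin{corollary}\label{cor:effective}
An essential curve $\gamma$ lies in $\Disks(T)$ if and only if
\[
H_*\Bigl(x_p\cdot\Mor_{H^n}\bigl(C(T),C(\tau_\gamma^kT)\bigr)\Bigr)
\]
is free over $\FF[x_q]/(x_q^2)$ for $k=0,2$ and all $p,q\in\pts$ on opposite sides of $\gamma$.
\end{corollary}
\begin{proof}
If $\gamma$ bounds a disk then its double separates $p$ from $q$ in the complement of $D^k(T)$. If not, Lemma~\ref{lem:nonsplit} gives $k\in\{0,2\}$ and points $p,q$ on opposite sides of $\gamma$ which lie on a non-split sublink of $D^k(T)$. No sphere in the complement of $D^k(T)$ separates these points.
\end{proof}

This requires at most $2n^2$ computations, each with a finite complex built from a diagram of $T$ and a braid word for $\tau_\gamma$.

\end{document}
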